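\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Gr}{\mathrm{G}}
\newcommand{\hull}[1]{\langle #1\rangle}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Nb}{\mathcal{N}}
\newtheorem{definition}{Definition}[section]
\newtheorem{thm}[definition]{Theorem}
\newtheorem{lem}[definition]{Lemma}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{cor}[definition]{Corollary}
\theoremstyle{definition}
\newtheorem{bem}[definition]{Remark}
\newtheorem{questions}[definition]{Questions}
\numberwithin{equation}{section}

\title{Density of Stability Zones for Quasiperiodic Functions on the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Novikov's problem asks for the global shape of the level lines of a function on the plane with $N$ quasiperiods. For $N=3$ and $N=4$ it is known that, after an arbitrarily small perturbation, all open level lines run along straight strips whose direction is governed by a stable set of integers. Dynnikov, Maltsev and Novikov left open whether this remains true for $N>4$. We prove that it does, for every $N$, in the $C^\infty$ topology and for all levels at once. In particular, the stability zones are dense in a generic smooth family of quasiperiodic functions. The proof combines a crossing argument with a study of the planes that contain an integer vector.
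\end{abstract}

\section{Introduction}

A nonsingular level line of a doubly periodic function on the plane is either closed or periodic. Novikov \cite{Nov82} raised the question of how much of this picture survives for \emph{quasiperiodic} functions, that is, for restrictions
\begin{equation}
 F|_{x+\Pi},\qquad F\in C^\infty(\T^N),\quad x\in\R^N,
\end{equation}
where $\Pi\subset\R^N$ is a two-dimensional subspace. An open level line has a \emph{strong asymptotic direction} $v\ne0$ if it can be parametrised as
\begin{equation}\label{eq:strong}
 \gamma(s)=sv+O(1).
\end{equation}
Following \cite{DN05}, a level $c$ is called \emph{topologically completely integrable} (TCI) if, in every plane $x+\Pi$, each nonsingular component of $\{F=c\}$ is closed or satisfies (\ref{eq:strong}). It is \emph{stably} TCI if this persists under perturbation of $F$ and $\Pi$. One speaks of \emph{topological resonance} if the direction $v$ always lies in the same rational hyperplane $W$. The regions of parameters in which open level lines persist with a fixed $W$ are the \emph{stability zones}. Two cases are understood:
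\begin{itemize}
\item For $N=3$ and generic $F$, the stability zones are dense in the space of all planes $\Pi$. This is due to Zorich \cite{Zor84} and Dynnikov \cite{Dyn93,Dyn99}.
\item For $N=4$ and $F$ in an open dense set, all levels are stably TCI for an open dense set of planes. This was announced by Novikov \cite{Nov99} and proved by Dynnikov and Novikov \cite{DN05}.
\end{itemize}
Much less is known for $N>4$. The levels that carry open lines always form an interval, which may be a single point \cite{DMN22,Mal24}. Dynnikov, Maltsev and Novikov point out that stable examples are easy to construct, and state as an open problem whether they are everywhere dense in smooth families when $N>4$ \cite[Section 1]{DMN22}.

The problem also has a physical origin. For $N=3$ the level lines are semiclassical electron trajectories in a metal, and $W$ can be read off from the conductivity in a strong magnetic field. Potentials with more quasiperiods are produced by superposing standing waves or periodic layers (see \cite{DMN22}).

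We answer the question in the affirmative. For every $N\ge4$ there is an open and dense set of pairs $(F,\Pi)$ for which the interval of open levels is nondegenerate and all levels are stably TCI with topological resonance (Theorem \ref{thm:main}). The main difficulty is to open up a degenerate interval by a perturbation that is small together with all its derivatives.

One motivation is the classification of quasiperiodically forced circle homeomorphisms by J\"ager and Stark \cite{JS06}. After suspension, the orbits of such a map are disjoint curves in the leaves of a linear foliation of $\T^3$. If their deviations from a straight line are bounded, then a rational relation between the rotation numbers comes with invariant strips. If the deviations are unbounded, then the map is transitive: minimality of the forcing carries a piece of a curve to any position, and a second curve that winds far enough has to cross it. We apply a similar crossing argument to the sets $\{F\le a\}$ and $\{F\ge b\}$ with $a<b$, which cannot meet. A lower bound for $b-a$ then bounds the deviations uniformly in $\Pi$, and prevents the hyperplane $W$ from changing as $\Pi$ moves.

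Some other ingredients also have precedents. Almost closed paths are concatenated much as in \cite{Fra89}, along the lattice staircases familiar from cut-and-project tilings. Tilting a plane out of a rational hyperplane goes back to \cite{Zor84}. Small translations of level curves are used in \cite{DMN22,Mal24}, and Step 3 of the main proof is modelled on the description of the zones for $N=3$ in \cite{Dyn99}.

Section \ref{sec:prelim} sets up the crossing argument. Section \ref{sec:cyl} proves a dichotomy for planes that contain an integer vector. In Section \ref{sec:general} we show that the two are incompatible on any open set of parameters that avoids the stability zones.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Throughout, $N\ge4$, and functions on $\T^N$ are identified with $\Z^N$-periodic functions on $\R^N$. Until Proposition \ref{prop:lines}, $F$ need only be continuous. We write $\Gr(E)$ for the space of two-dimensional subspaces (\emph{planes}) of a subspace $E$, and $\Gr=\Gr(\R^N)$. The affine planes $x+\Pi$ are the \emph{leaves} of $\Pi$, and $B(x,\delta)$ is an open ball in $\R^N$. Two subspaces \emph{meet} if their intersection is nonzero.

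A subspace is \emph{rational} if it is spanned by integer vectors. The \emph{hull} $\hull X$ is the smallest rational subspace containing $X$. We use Kronecker's theorem in the following form. If $X$ is a subspace, $\Gamma$ has finite index in $\hull X\cap\Z^N$ and $\delta>0$, then for some $T$ the set $\{p\in X: |p|\le T\}+\Gamma$ is $\delta$-dense in $\hull X$.

\begin{definition}[Irrational Planes]
Let $E$ be rational with $\dim E\ge3$. A plane $\Pi\subset E$ is \emph{dense} in $E$ if $\hull\Pi=E$. A dense plane is \emph{totally irrational} in $E$ if it meets no rational subspace of codimension two in $E$. It is \emph{admissible} in $E$ if it meets no rational subspace of codimension three in $E$.
\end{definition}

Totally irrational planes are admissible, and they form a dense subset of $\Gr(E)$.

\begin{definition}[Thresholds]
The set $\{F\le c\}$ \emph{percolates at $x$} if $x$ lies in an unbounded component of $(x+\Pi)\cap\{F\le c\}$, and similarly for $\{F\ge c\}$. A \emph{slice} is a set $S=x+E$ with $E\supset\Pi$ rational. We put
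\begin{align*}
 c^-(S,\Pi)&=\inf\{c : \{F\le c\}\text{ percolates at some point of }S\},\\
 c^+(S,\Pi)&=\sup\{c : \{F\ge c\}\text{ percolates at some point of }S\},
\end{align*}
and call $c^+-c^-$ the \emph{gap}.
\end{definition}

Every statement below about sublevel sets has a twin for superlevel sets, obtained by replacing $F$ with $-F$.

\begin{lem}\label{lem:limit}
Let $x_k\to x$, $\Pi_k\to\Pi$ and $c_k\to c$. Suppose that $X_k\ni x_k$ are connected subsets of $(x_k+\Pi_k)\cap\{F\le c_k\}$ whose diameters tend to infinity. Then $x$ lies in an unbounded connected set $X\subset(x+\Pi)\cap\{F\le c\}$. If a linear form $\mu$ oscillates by at most $C$ on each $X_k$, then $X$ can be chosen so that $\mu$ is bounded on it.
\end{lem}
\begin{proof}
We may take the $X_k$ closed. Given $r$, for large $k$ the component of $x_k$ in $X_k\cap\overline{B(x_k,r)}$ reaches the boundary of this ball. Take a Hausdorff limit of these continua, and then the union over $r$.
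\end{proof}

Consequently the infimum and supremum above are attained. Moreover, $c^-$ is lower and $c^+$ is upper semi-continuous in $\Pi\in\Gr(E)$.

\subsection{Barriers}

\begin{definition}[Barriers]
A path $\gamma$ from $\R$ into a leaf \emph{follows} a line $\lambda$ of that leaf \emph{within distance $R$} if it stays in the $R$-neighbourhood of $\lambda$ and tends to the two different ends of $\lambda$ as $s\to\pm\infty$. Such a path is a \emph{barrier}, and its \emph{direction} is that of $\lambda$. It is \emph{below $a$} if $F\le a$ on it, and \emph{above $b$} if $F\ge b$ on it.
\end{definition}

A barrier meets every connected subset of its leaf that has points on both sides of the $R$-neighbourhood of $\lambda$. In particular, two barriers in one leaf with different directions intersect.

Barriers are produced by the next lemma. For $\eta>0$ fix $\delta=\delta(F,\eta)>0$ such that $|F(y)-F(y')|\le\eta$ whenever $|y-y'|\le(2N+5)\delta$.

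\begin{lem}\label{lem:connect}
Suppose that $\{F\le c\}$ percolates at $x$. Then there are a vector $v\in\Pi\setminus\{0\}$, a subgroup $\Gamma$ of finite index in $\hull v\cap\Z^N$, a number $R$ and a neighbourhood $\Nb$ of $\Pi$ in $\Gr$ such that the following hold for all $\Pi'\in\Nb$.
\begin{itemize}
\item[(a)] If $p,p'\in B(x,\delta)+\Gamma$ lie in one leaf of $\Pi'$, then they are joined in that leaf by a path in $\{F\le c+\eta\}$ which stays within $R$ of the segment $[p,p']$.
\item[(b)] If $v'\in\Pi'\cap\hull v$ is close enough to $v$ and $y\in x+\hull v$, then the line $y+\R v'$ is followed within distance $R$, in $y+\Pi'$, by a barrier below $c+\eta$.
\end{itemize}
\end{lem}
\begin{proof}
(a) Let $X$ be the unbounded component containing $x$. Its $\delta$-neighbourhood $X'$ in $x+\Pi$ is path connected. By compactness of $\T^N$ there are $x_1,x_2,\ldots\in X$ and $g_k\in\Z^N$ with $|x_k|\to\infty$ and $|x_k-x_1-g_k|<\delta$. Choose a basis $e_i=g_{k_i}$ $(1\le i\le r)$ of the span $V$ of the $g_k$, and let $\Gamma_0$ be the lattice it generates. The vectors $g_k/|g_k|$ accumulate at some $v\in V\cap\Pi$. Put $\Gamma=\Gamma_0\cap\hull v$.

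Choose paths in $X'$: a path $\gamma_0$ from $x$ to $x_1$, and paths $\gamma_i$ from $x_1$ to $x_{k_i}$. Let $P$ be the orthogonal projection onto $\Pi'$. Take $\Nb$ so small that $P$ moves the points of $\gamma_0-x$ and of all $\gamma_i-x_1$ by less than $\delta$. Then each $e_i$ is within $2\delta$ of $\Pi'$.

Let $p\in B(x+g,\delta)$ and $p'\in B(x+g',\delta)$ lie in a leaf $L$ of $\Pi'$, where $g,g'\in\Gamma$. The path $p+P(\gamma_0-x)$ lies in $L$ and is $2\delta$-close to $\gamma_0+g$. It ends in $B(x_1+g,2\delta)$, from where we go straight to the orthogonal projection of $x_1+g$ onto $L$. We do the same for $p'$. In particular, the segment $x_1+[g,g']$ is within $2\delta$ of $L$.

Now choose $g=h_0,h_1,\ldots,h_n=g'$ with steps $\pm e_i$, such that each $h_l$ is a vertex of a cell of $\Gamma_0$ that intersects $[g,g']$. Then $x_1+h_l$ is within $(2N+2)\delta$ of its orthogonal projection $q_l$ onto $L$. If $h_{l+1}=h_l+e_i$, the path $q_l+P(\gamma_i-x_1)$ is $(2N+3)\delta$-close to $\gamma_i+h_l$. It ends within $\delta$ of $q_{l+1}=q_l+Pe_i$, and we add a segment to reach that point. Steps $-e_i$ are traversed backwards. The resulting path stays within $(2N+5)\delta$ of $X+\Z^N$, and within a fixed distance $R$ of $[p,p']$.

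(b) By Kronecker's theorem there is $T$ such that $\{sv:|s|\le T\}+\Gamma$ is $\delta/2$-dense in $\hull v$. If $T|v'-v|<\delta/2$, then the line $y+\R v'$ visits $B(x,\delta)+\Gamma$ with bounded gaps. Join successive visits by (a).
\end{proof}

\begin{lem}\label{lem:direction}
Let $\Pi$ be dense in $E$, and let $S=x+E$ have positive gap. Then there is a line $\ell=\ell(S,\Pi)\subset\Pi$ with the following properties.
\begin{itemize}
\item[(a)] For $a>c^-$ and $b<c^+$ there is $R$ such that every line in $S$ parallel to $\ell$ is followed within distance $R$, in its own leaf, by a barrier below $a$ and by a barrier above $b$.
\item[(b)] Every barrier in $S$ that is below some $a<c^+$, or above some $b>c^-$, has direction $\ell$.
\item[(c)] The hull $W=\hull\ell$ is a proper subspace of $E$.
\item[(d)] If $W$ has codimension one in $E$, then for given $a$ and $b$ statement (a) holds, with a uniform $R$, for all $\Pi'\in\Gr(E)$ near $\Pi$ and the direction $\Pi'\cap W$.
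\end{itemize}
\end{lem}
\begin{proof}
By Lemma \ref{lem:connect}(b), $S$ contains barriers below any $a>c^-$ and above any $b<c^+$. Translating a barrier by $k+y$, with $k\in E\cap\Z^N$ and $y\in E$ small, changes the values of $F$ on it only slightly. By Kronecker's theorem, each leaf in $S$ contains such translates within a bounded distance of each of its points. Hence a barrier below $a$ and a barrier above $b>a$ have disjoint translates in a common leaf, and so they are parallel. This proves (a) and (b).

By (b), the vector $v$ of Lemma \ref{lem:connect} spans $\ell$ whenever $x\in S$ and $c+\eta<c^+$. If $W=E$, then $B(x,\delta)+\Gamma$ is relatively dense in $x+\Pi$. Lemma \ref{lem:connect}(a) then gives barriers below $c+\eta$ in all directions, contrary to (b). This proves (c). For (d), apply Lemma \ref{lem:connect}(b) to the lines in which a leaf of $\Pi'$ cuts the hyperplanes $x+k+W$, $k\in E\cap\Z^N$. These lines are equally spaced.
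\end{proof}

\subsection{Transport of Chains and Bounded Deviations}

We keep the assumptions of Lemma \ref{lem:direction}. Let $c^-\le c<c+\eta<c^+$ and $\delta=\delta(F,\eta)$, and let $K$ be the set of points of $S$ at which $\{F\le c\}$ percolates. It is closed by Lemma \ref{lem:limit}, and invariant under $E\cap\Z^N$. A \emph{chain} is a sequence $(q_i)_{i\in\Z}$ in $K$ with $|q_{i+1}-q_i|\le\delta/4$. A chain need not lie in one leaf, but modulo $W$ it can be transported into one.

\begin{lem}\label{lem:transport}
The following holds for all $\Pi'\in\Gr(E)$ near $\Pi$. Let $L\subset S$ be a leaf of $\Pi'$, and let $\pi:S\to L$ be an affine map with $\pi(q)-q\in W$ for all $q$. Then for every chain $(q_i)$ there is a path $\gamma:\R\to L\cap\{F\le c+\eta\}$ such that $|\gamma(s)-\pi(q_i)|$ is bounded for $i\in\Z$ and $s\in[i,i+1]$.
\end{lem}
\begin{proof}
Modulo $E\cap\Z^N$, the set $K$ is covered by finitely many balls $B(x_j,\delta/4)$ with $x_j\in K$. Apply Lemma \ref{lem:connect} at each $x_j$. The intersection $\Gamma$ of the resulting groups has finite index in $W\cap\Z^N$. Let $v$ span $\ell$, and choose $T$ such that $\{sv:|s|\le T\}+\Gamma$ is $\delta/8$-dense in $W$. If $\Pi'$ is near $\Pi$, it contains a vector $v'$ with $T|v'-v|<\delta/8$. Hence for some $|s_i|\le T$ the point $p_i=\pi(q_i)+s_iv'\in L$ lies in $B(q_i,\delta/4)+\Gamma$. If $q_i\in B(x_j+k,\delta/4)$, then both $p_i$ and $p_{i+1}$ lie in $B(x_j+k,\delta)+\Gamma$. Join them by Lemma \ref{lem:connect}(a).
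\end{proof}

\begin{lem}\label{lem:bounded}
Suppose that $W$ is the kernel of a linear form $\mu$ on $E$. Then $\mu$ oscillates by at most $C$ on every unbounded component of $\{F\le c\}$ in a leaf in $S$. The constant $C$ depends only on $F$, $\eta$, $E$ and $\mu$, and not on $\Pi$.
\end{lem}
\begin{proof}
Choose $n$ such that, among any $n$ points of $E$, two are $\delta/4$-close modulo $E\cap\Z^N$. Suppose that $\mu$ oscillates by more than $n\delta\|\mu\|$ on an unbounded component $X$. Then $X$ contains $n$ points at which the values of $\mu$ differ pairwise by at least $\delta\|\mu\|$. Two of them satisfy $|x'-x-g|\le\delta/4$ with $g\in E\cap\Z^N$, and necessarily $\mu(g)\neq0$. Go from $x$ to $x'$ in small steps within $X$, step to $x+g$, and repeat periodically. This gives a chain along which $\mu$ is unbounded above and below. Lemma \ref{lem:transport} with $\Pi'=\Pi$ turns it into a path in $\{F\le c+\eta\}$ with the same property. Such a path crosses the barriers above any $b\in(c+\eta,c^+)$, which is impossible.
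\end{proof}

\subsection{Regular Pairs and Their Level Lines}

\begin{definition}[Regular Pairs]
A pair $(F,\Pi)$ is \emph{regular} if there are a rational hyperplane $W\not\supset\Pi$ of $\R^N$, levels $a<b$ and a number $R$ with the following property. For all $\Pi'\in\Gr$ near $\Pi$, every line parallel to $\Pi'\cap W$ is followed within distance $R$, in its leaf of $\Pi'$, by a barrier below $a$ and by a barrier above $b$.
\end{definition}

The regular pairs form an open subset of $C^0(\T^N)\times\Gr$, on which $W$ is locally constant. Lemma \ref{lem:direction} gives the following criterion.

\begin{lem}\label{lem:criterion}
Let $\Pi$ be dense in $\R^N$ and let the slice $\R^N$ have positive gap. If $\hull\ell$ is a hyperplane, then $(F,\Pi)$ is regular. This is always the case when $\Pi$ is totally irrational in $\R^N$.
\end{lem}

We shall twice use that the plane is unicoherent. If $Z$ is a closed connected subset of a plane, then every component of its complement has connected boundary.

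\begin{prop}\label{prop:lines}
Let $F$ be smooth and $(F,\Pi)$ regular. Suppose that for some $w\in\Pi\setminus W$
\begin{equation}\label{eq:nonflat}
 \partial_wF,\ \partial_w^2F,\ \ldots,\ \partial_w^{N+1}F\quad\text{have no common zero.}
\end{equation}
Then the following hold in every leaf of $\Pi$.
\begin{itemize}
\item[(a)] Each component of each level set lies in a strip of width $2R$ parallel to $\Pi\cap W$.
\item[(b)] Each nonsingular component is closed or has a strong asymptotic direction in $\Pi\cap W$.
\item[(c)] Each level $c\in(a,b)$ has an unbounded component.
\end{itemize}
\end{prop}
\begin{proof}
(a) A level set avoids either all barriers below $a$ or all barriers above $b$.

(c) Let $Z$ be the component of $\{F\le c\}$ containing a barrier below $a$. Consider the component of its complement that contains a barrier above $b$. Its boundary is connected, lies in $\{F=c\}$ and separates the two barriers, so it is unbounded.

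(b) Let $v$ span $\Pi\cap W$, and write the points of the leaf as $x+uv+sw$. We regard $u$ as increasing to the right. Fix $c$ and an open strip $\Sigma$ parallel to $v$ that contains the closure of the given component. By (\ref{eq:nonflat}), compactness and Rolle's theorem, the number of points of $\{F=c\}\cap\Sigma$ on a line $\{u=u_0\}$ is bounded independently of $u_0$.

A \emph{fold} on such a line is a nonsingular compact arc of $\{F=c\}\cap\Sigma$ that meets the line only at its endpoints, transversally, and otherwise lies to its left. Its \emph{depth} is its extent in $u$. Different folds on one line have different endpoints.

Suppose that there are arbitrarily deep folds, and that some line carries $k$ folds of depth less than $D$. These persist under $C^1$-small perturbations of $F$. The times $u$ at which $F(\,\cdot+uv)$ is $C^1$-close to $F$ are relatively dense. So the lines carrying $k$ folds of depth less than $D$ form an open and relatively dense set. By Sard's theorem, one of these lines cuts a very deep fold transversally, at a distance greater than $D$ from a leftmost point of that fold. The subarc around that point is one more fold on this line. By induction some line carries arbitrarily many folds, which is a contradiction.

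Thus the depth of folds is bounded, and the same holds with left and right exchanged. An open nonsingular component is a properly embedded line in $\Sigma$. Its two ends cannot go to the same side, so we may assume that $u\to\pm\infty$ along it. By the bound on the depth, $u$ never falls more than a constant below an earlier value. Parametrising the curve so that it first reaches $u=k$ at time $k\in\Z$, we obtain (\ref{eq:strong}).
\end{proof}

\section{The Cylindrical Case}\label{sec:cyl}

If a dense plane contains an integer vector, its leaves project to cylinders in $\T^N$. For generic $F$, the barriers then either cross these cylinders from end to end or close up around them.

\begin{thm}\label{thm:cyl}
Let $\Pi$ be dense in $\R^N$ and contain a primitive vector $\xi\in\Z^N$. Then for every $F$ in a residual subset of $C^\infty(\T^N)$ one of the following holds.
\begin{itemize}
\item[(a)] The pair $(F,\Pi)$ is regular.
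\item[(b)] There are $a<b$ and $R$ such that, for all planes $\Pi'\ni\xi$ near $\Pi$, every line parallel to $\xi$ is followed within distance $R$, in its leaf of $\Pi'$, by a barrier below $a$ and by a barrier above $b$.
\end{itemize}
\end{thm}

\begin{proof}
A \emph{cylinder} is the image of a leaf in $\T^N$. It is injectively immersed as a copy of $\Pi/\Z\xi$. We call the two ends of $\Pi/\Z\xi$ left and right. A \emph{loop} is a closed curve of class $\xi$ in a cylinder. Put
\[
 a_0=\inf_\beta\max_\beta F,\qquad b_0=\sup_\beta\min_\beta F,
\]
where $\beta$ ranges over all loops in all cylinders.

If $a_0<b_0$, there are loops on which $F<a$ and loops on which $F>b$, for some $a<b$. These inequalities persist when the lifted loops are projected to a nearby plane $\Pi'\ni\xi$ and translated slightly. Kronecker's theorem then gives (b).

If $a_0>b_0$, choose $b_0<a<b<a_0$. For $b_0<a'<a$ the set $\{F>a'\}$ contains no loop. Hence in each compact essential annulus of a cylinder, $\{F\le a'\}$ contains a continuum joining the two boundary curves. So $\{F<a\}$ contains paths in leaves whose extent transverse to $\xi$ is arbitrarily large, and the same is true of $\{F>b\}$. By Lemma \ref{lem:limit} the gap of $\R^N$ is positive, and by Lemma \ref{lem:direction}(a) we have $\ell\neq\R\xi$. If two independent integer forms vanished on $\ell$, then a nonzero integer combination of them would also vanish on $\xi$, and hence on $\Pi$. As $\Pi$ is dense, $\hull\ell$ is therefore a hyperplane, and Lemma \ref{lem:criterion} gives (a).

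It remains to exclude $a_0=b_0$ for generic $F$. Put $j=N-2\ge2$.

\medskip\noindent\textbf{Step 1: Genericity.}
For a cylinder $L$, let $Z(L,c)$ be the set of critical points of $F|_L$ with value $c$. The differentials $dF(z)$ at these points lie in the $j$-dimensional annihilator of $\Pi$. A \emph{circuit} is a set $\{z_1,\ldots,z_r\}\subset Z(L,c)$ whose differentials are minimally linearly dependent, so that $1\le r\le j+1$. For $F$ in a residual set we have:
\begin{itemize}
\item[(G)] Each level $c$ carries at most one circuit. If there is one, it is the whole of the corresponding set $Z(L,c)$, and its points are nondegenerate critical points of $F|_L$.
\end{itemize}
Indeed, the $r$-tuples of distinct points in a common cylinder form a countable union of submanifolds of $(\T^N)^r$ of dimension $j+2r$. Being a circuit imposes $2r+(r-1)+(j-r+1)=j+2r$ independent conditions on the jets of $F$. These express criticality, equality of the values, and rank $r-1$ of the differentials. A degenerate Hessian adds one condition. A further point of $Z(L,c)$ adds two dimensions and three conditions. For two disjoint circuits, equality of their values adds one condition. So (G) follows from the multijet transversality theorem \cite[Theorem II.4.13]{GG73}, by which the multijet of a generic function avoids any given submanifold whose codimension exceeds the dimension of the source.

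From now on assume that (G) holds and that $a_0=b_0=c$.

\medskip\noindent\textbf{Step 2: Necks.}
By (G), the set $\{F=c\}$ is a smooth hypersurface except possibly at one point. By Sard's theorem, almost every leaf and almost every circle parallel to $\xi$ is transverse to it. Among all smooth embedded loops transverse to $\{F=c\}$, let $n$ be the least number of intersection points. We have $n\ge2$, since $a_0=b_0=c$. Call a loop that attains this minimum a \emph{neck}.

Let $A$ be an annulus bounded by two disjoint necks in one cylinder. If the level set in $A$ is nonsingular, it consists of circles, of \emph{through arcs} joining the two necks, and of \emph{returning arcs} with both ends on the same neck. In fact,
\begin{itemize}
\item[($*$)] if $\{F=c\}\cap A$ is nonsingular, then it has $n$ through arcs.
\end{itemize}
For a returning arc cuts a disc off $A$. Rerouting the neck just outside this disc, parallel to the arc, gives a loop with at most $n-2$ intersection points.

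Small translates of a neck are necks, and they occur with bounded gaps along every cylinder. So there is a compact family of annuli bounded by such translates, with the property that each right boundary is the left boundary of another member, and that each loop lies to the right of some member. We take the members long enough that successive ones leave every compact part of the cylinder.

Call $A$ \emph{high} if every arc of $\{F>c\}$ on its left boundary is joined to its right boundary by a path in $A\cap\{F>c\}$. Define \emph{low} in the same way with $\{F<c\}$. Both properties are open in $(A,c)$. If all annuli of the family were high, they would be high at some level $c+\eta>c$. Concatenating paths, we would obtain from each of their left boundaries a ray in $\{F>c+\eta\}$ going to the right end. Every loop meets such a ray, so $a_0\ge c+\eta$, which is false. Hence some annulus $A^+$ is not high. In the same way, some annulus $A^-$ is not low.

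\medskip\noindent\textbf{Step 3: Both annuli contain the circuit.}
Suppose that $A^+$ contains no circuit. Then there is $y\in\R^N$ with $\partial_yF<0$ at all points of $Z(L,c)\cap A^+$, where $L\supset A^+$ is the cylinder. Take the gradient of $F|_{A^+}$, and interpolate it near the boundary with its component along the boundary. This gives a vector field $X$, tangent to the boundary, with $XF\ge0$, and with $XF>0$ at the noncritical points of level $c$. After multiplying $X$ by a large constant, we have $XF>\partial_yF$ on $\{F=c\}\cap A^+$.

Let $\psi_t$ be the flow of $X$, let $\varepsilon>0$ be small, and let $|y'-\varepsilon y|\le\varepsilon^2$. Then
\[
 F(\psi_\varepsilon p)-F(p+y')=\varepsilon\,(XF-\partial_yF)(p)+O(\varepsilon^2)
\]
is positive near the level set. Hence, for $p\in A^+$, the inequality $F(p+y')>c$ implies $F(\psi_\varepsilon p)>c$. Choose $y'$ so that the level set in $A^++y'$ is nonsingular. By ($*$) this annulus is high, as one sees by moving alongside the through arcs. Applying $\psi_\varepsilon$ to the corresponding paths shows that $A^+$ is high, a contradiction.

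The same argument applies to $A^-$. By (G), the two annuli lie in one cylinder $L$ and contain the same circuit $Z(L,c)=\{z_1,\ldots,z_r\}$. Let $A\subset L$ be an annulus bounded by necks that contains them both.

\medskip\noindent\textbf{Step 4: Resolutions.}
For $\sigma\in\{+,-\}^r$, raise or lower $F|_A$ slightly near each $z_i$, according to the sign $\sigma_i$, by adding a bump function. Let $C_\sigma$ be the resulting nonsingular level set at level $c$. We orient it as the boundary of the superlevel set. Call $\sigma$ \emph{mixed} if it contains both signs.

Lowering $F$ does not make $A^+$ high. So $C_{(-,\ldots,-)}\cap A^+$ has a returning arc, and $A$ contains a loop that meets $C_{(-,\ldots,-)}$ in fewer than $n$ points. Using $A^-$ in the same way, we find:
\begin{equation}\label{eq:constant}
 C_\sigma\text{ has fewer than $n$ through arcs if $\sigma$ is constant.}
\end{equation}

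For small $y\in\Pi^\perp$, the function $F(\,\cdot+y)|_A$ has a nondegenerate critical point near $z_i$, with value $c+s_i(y)$. Here $s_i$ is smooth, $s_i(0)=0$ and $ds_i(0)=dF(z_i)$. If each $s_i(y)$ is nonzero and has the sign $\sigma_i$, then by the Morse lemma with parameters the level set in $A+y$ is isotopic to $C_\sigma$. In that case $C_\sigma$ has $n$ through arcs, by ($*$). So no constant $\sigma$ arises from a small $y$.

Let $\sum\lambda_i\,ds_i(0)=0$ be the linear relation of the circuit, in which all $\lambda_i\ne0$. Every sign vector other than $\pm(\operatorname{sign}\lambda_i)_i$ arises from arbitrarily small $y$. Therefore the $\lambda_i$ all have the same sign, and
\begin{equation}\label{eq:mixed}
 C_\sigma\text{ has $n$ through arcs if $\sigma$ is mixed.}
\end{equation}

Next we show that $r=j+1$. Otherwise $Y=\{s_1=\dots=s_{r-1}=0\}$ is a manifold of positive dimension near $0$. Suppose that $s_r$ vanishes on $Y$ near $0$. Then the $ds_i$ are dependent at all these points, which gives uncountably many circuits at level $c$, contrary to (G). So $s_r(y)\ne0$ for some small $y\in Y$. Moving $y$ slightly, we can give $s_1,\ldots,s_{r-1}$ the sign of $s_r$. This produces a constant $\sigma$, which is impossible. Thus $r=j+1\ge3$.

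\medskip\noindent\textbf{Step 5: The contradiction.}
Changing one sign either creates or removes a small circle, or performs an oriented band surgery, which involves at most two components. By (\ref{eq:constant}), the curve $C_{(+,\ldots,+)}$ has a returning arc $\alpha$ on the left and a returning arc $\alpha'$ on the right. By (\ref{eq:mixed}), changing any one sign removes all returning arcs. So these are the only two, and every $z_i$ is a saddle whose band joins $\alpha$ to $\alpha'$.

Perform the surgery at $z_1$. It replaces $\alpha$ and $\alpha'$ by two through arcs $\tau$ and $\tau'$, one oriented from left to right and the other from right to left. All remaining bands are attached to $\tau\cup\tau'$. If the band at $z_i$ joined $\tau$ to $\tau'$, surgery along it would create returning arcs. This contradicts (\ref{eq:mixed}), because the sign vector with minus signs exactly at $1$ and $i$ is mixed when $r\ge3$.

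Hence each remaining band has both ends on $\tau$ or both ends on $\tau'$. Surgery along all of them turns $\tau$ into a compact one-manifold with the same two boundary points, which still contains a through arc. The same holds for $\tau'$. So $C_{(-,\ldots,-)}$ has $n$ through arcs, contrary to (\ref{eq:constant}).
\end{proof}

\section{The General Case}\label{sec:general}

\begin{thm}\label{thm:main}
For every $N\ge4$ there is an open and dense set $\mathcal Z\subset C^\infty(\T^N)\times\Gr$, with a locally constant choice of a rational hyperplane $W\not\supset\Pi$, such that the following hold for all $(F,\Pi)\in\mathcal Z$.
\begin{itemize}
\item[(a)] All components of all level sets, in all leaves, lie in strips of uniformly bounded width parallel to $\Pi\cap W$.
\item[(b)] Every nonsingular component is closed or has a strong asymptotic direction in $\Pi\cap W$.
\item[(c)] For all $c$ in a nondegenerate interval, every leaf contains an unbounded component of $\{F=c\}$.
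\end{itemize}
In particular, all levels are stably TCI with topological resonance.
\end{thm}

\begin{proof}
Let $\mathcal Z$ be the set of regular pairs that satisfy (\ref{eq:nonflat}) for some $w\in\Pi\setminus W$. It is open, and (a)--(c) hold by Proposition \ref{prop:lines}. For fixed $w$, condition (\ref{eq:nonflat}) is dense by jet transversality, since it excludes the solutions of $N+1$ equations on $\T^N$. So it suffices to prove that the regular pairs are dense.

Suppose instead that a nonempty open set $\U\times O$ contains no regular pair. For a rational hyperplane $H$ we put $O_H=O\cap\Gr(H)$. We write $H=\ker h$ with $h$ a primitive integer form, and $S_t=\{h=t\}$. The thresholds of the slice $S_t$ depend only on $t\in\R/\Z$.

\medskip\noindent\textbf{Step 1: A uniform gap.}
Let $F\in\U$. We claim that for $t\ne t'$ in $\R/\Z$ there is $\theta>0$ such that
\begin{equation}\label{eq:margin}
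 c^+(S_t,\Pi)\ \ge\ c^-(S_{t'},\Pi)+\theta\qquad\text{for all }\Pi\in O_H.
\end{equation}

We first prove this with $\theta=0$. Suppose that $c^+(S_t,\Pi)<a<b<c^-(S_{t'},\Pi)$. By Lemma \ref{lem:limit} there is $D$ such that, in the leaves of all $\Pi'\in\Gr$ near $\Pi$, the components of $\{F\ge a\}$ that intersect $S_t$ have diameter at most $D$. Take such a $\Pi'\in O$ which is totally irrational in $\R^N$, and a leaf $L$ of it.

Let $Z$ be the union of the line $L\cap S_t$ with all components of $L\cap\{F\ge a\}$ that intersect this line. It is closed, connected and contained in a strip. Its points with $F>a$ are interior points. Consider the component of $L\setminus Z$ that contains one side of the strip. Its boundary is connected, unbounded and contained in $\{F\le a\}$. Hence $c^-(\R^N,\Pi')\le a$. In the same way, $c^+(\R^N,\Pi')\ge b$. By Lemma \ref{lem:criterion} the pair $(F,\Pi')$ is regular, a contradiction.

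Now choose a smooth function $\varphi$ on $\R/\Z$ with $F+\varphi\circ h\in\U$ and $\theta:=\varphi(t')-\varphi(t)>0$. This perturbation shifts the thresholds of each $S_s$ by $\varphi(s)$. Applying the case just proved to it gives (\ref{eq:margin}).

Adding (\ref{eq:margin}) for $(t,t')$ and for $(t',t)$ has two consequences.
\begin{itemize}
\item[(i)] For any three distinct slices there is $\theta>0$ such that, for each $\Pi\in O_H$, at least two of them have gap at least $\theta$.
\item[(ii)] For each $\Pi\in O_H$, all slices but at most one have positive gap.
\end{itemize}
Let $\Pi\in O_H$ be dense in $H$. Since barriers can be translated to nearby slices, Lemma \ref{lem:direction}(b) shows that $\ell(S_t,\Pi)$ is locally constant in $t$. By (ii) it is the same line $\ell(\Pi)$ for all slices with positive gap. If $\Pi$ is totally irrational in $H$, then $M(\Pi):=\hull{\ell(\Pi)}$ is a hyperplane of $H$.

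\medskip\noindent\textbf{Step 2: A reference subspace.}
Choose $F_1\in\U$, a rational hyperplane $H_1$, and a plane $\Pi_1\in O_{H_1}$ that is totally irrational in $H_1$. Let $W_1=M(\Pi_1)$. This is a rational subspace of codimension two in $\R^N$, and $\Pi_1\cap W_1$ is a line $\R v_1$. Apply Lemma \ref{lem:connect}(b) and its twin in a slice with positive gap. After shrinking $\U$ and $O$ around $F_1$ and $\Pi_1$, we obtain points $x^\pm$ and levels $a_1<b_1$ with the following property.
\begin{itemize}
\item[(R)] Let $F\in\U$, $\Pi\in O$ and $0\ne v\in\Pi\cap W_1$. Then each leaf of $\Pi$ that intersects $x^-+W_1$ contains a barrier below $a_1$ with direction $\R v$. Each leaf that intersects $x^++W_1$ contains a barrier above $b_1$ with direction $\R v$.
\end{itemize}
We take $O$ to be the set of graphs of linear maps $\Pi_1\to\Pi_1^\perp$ of norm less than some small $\rho$. In this chart every $O_H$ is convex.

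In Steps 3 and 4, $F\in\U$ and the rational hyperplane $H$ are fixed, with $O_H\neq\emptyset$. Irrationality and admissibility refer to $H$.

\medskip\noindent\textbf{Step 3: The hyperplane does not move.}
We claim that there is a single rational hyperplane $M$ of $H$ such that $\ell(\Pi)\subset M$ for all admissible $\Pi\in O_H$.

The planes that are not admissible form a countable union of algebraic subsets of codimension at least two. So the admissible planes in the convex set $O_H$ form a connected set. It is therefore enough to fix an admissible $\Pi_*\in O_H$, put $W=\hull{\ell(\Pi_*)}$, and prove the following: $M(\Pi)$ is the same for all totally irrational $\Pi$ near $\Pi_*$, and contains $W$. If $W$ has codimension one in $H$, this follows from Lemma \ref{lem:direction}(b),(d). So let $W$ have codimension two.

Let $\Pi_k,\Pi_k'\to\Pi_*$ be two sequences of totally irrational planes in $O_H$. It suffices to show that $M(\Pi_k)=M(\Pi_k')\supset W$ for some $k$. By (i), after passing to a subsequence, one slice $S$ has gap at least $\theta$ for all $\Pi_k$ and all $\Pi'_k$. We may also assume that
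\[
 c^-(S,\Pi_k)\to\alpha,\qquad c^-(S,\Pi_k')\to\alpha',\qquad\alpha\le\alpha'.
\]
Put $\eta=\theta/4$ and $c=\alpha+\eta$. For large $k$ we have $c^-(S,\Pi_k)<c$, while $c^+(S,\Pi_k)$ and $c^+(S,\Pi_k')$ exceed $c+2\eta$. By semi-continuity, $c^-(S,\Pi_*)<c<c+\eta<c^+(S,\Pi_*)$. So Lemma \ref{lem:transport} applies to $\Pi_*$. Let $K$ and $\delta$ be as in that lemma.

Fix a large $k$. By Lemma \ref{lem:limit}, a barrier below $c$ in a leaf of $\Pi_k$ in $S$ lies within $\delta/16$ of $K$. Hence there is a chain in $K$ that follows this barrier from end to end. Since $\Pi_k$ does not meet $W$, the subspace
\[
 \Omega=W+\ell(\Pi_k)
\]
is a hyperplane of $H$.

Now let $\Pi''\in\Gr(H)$ be any plane close to $\Pi_k'$. Then $H=\Pi''\oplus W$. Lemma \ref{lem:transport}, applied with the projection along $W$, shows that each leaf of $\Pi''$ in $S$ contains a barrier below $c+\eta$ with direction $\Pi''\cap\Omega$. By Lemma \ref{lem:direction}(d) for $\Pi'_k$, the same leaf contains a barrier above $c+2\eta$ with direction $\Pi''\cap M(\Pi_k')$. The two barriers are disjoint. So $\Pi''\cap\Omega=\Pi''\cap M(\Pi'_k)$ for an open set of planes $\Pi''$, which forces $\Omega=M(\Pi_k')$. Taking $\Pi''$ close to $\Pi_k$ instead gives $\Omega=M(\Pi_k)$. This proves the claim.

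\medskip\noindent\textbf{Step 4: Directions of closed barriers.}
Let $\Pi_*\in O_H$ contain a nonzero integer vector $\xi$. Suppose that there are $a<b$ and $R$ such that every line parallel to $\xi$ is followed within distance $R$, in its leaf of $\Pi_*$, by barriers below $a$ and above $b$. We claim that $\xi\in M$.

Write $M=\ker\mu$ in $H$, and let $\Pi_k\to\Pi_*$ be totally irrational. By (i) we may assume that one slice $S$ has gap at least $\theta=4\eta$ for all $\Pi_k$, and that $c^-(S,\Pi_k)\to\alpha$. For large $k$, both $\{F\le\alpha+\eta\}$ and $\{F\ge\alpha+2\eta\}$ have unbounded components in leaves of $\Pi_k$ in $S$. By Step 3 and Lemma \ref{lem:bounded}, the oscillation of $\mu$ on these components is bounded independently of $k$. Translate them by vectors of $H\cap\Z^N$ so that they intersect a fixed compact set. Lemma \ref{lem:limit} then gives unbounded connected sets
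\[
 X^-\subset\{F\le\alpha+\eta\},\qquad X^+\subset\{F\ge\alpha+2\eta\}
\]
in leaves of $\Pi_*$, on which $\mu$ is bounded.

If $\mu(\xi)\ne0$, both sets are unbounded in the direction transverse to $\xi$. Then $X^-$ meets a barrier above $b$, and $X^+$ meets a barrier below $a$. This gives $b\le\alpha+\eta<\alpha+2\eta\le a$, which is absurd.

\medskip\noindent\textbf{Step 5: Too many directions.}
Complete $v_1$ to a basis $v_1,w_1$ of $\Pi_1$. As $W_1\not\subset\Pi_1$, there is a hyperplane $H_0\supset\Pi_1$ that does not contain $W_1$. Every hyperplane near $H_0$ is transverse to $W_1$ and contains a plane of $O$ that meets $W_1$.

Since $\dim H_0\ge3$, we can choose three independent vectors in $H_0$ as follows. The first two are close to $w_1$ and independent modulo $W_1$, and the third is close to $v_1$. Perturb them slightly in $\R^N$. We arrange that the first two become multiples of primitive integer vectors $\xi$ and $\xi'$, and that the third becomes a vector $u$ for which
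\[
 \Pi=\R\xi+\R u\qquad\text{and}\qquad\Pi'=\R\xi'+\R u
\]
are dense in $\R^N$. Both planes lie in $O$, and they are contained in a common hyperplane near $H_0$.

Choose $F\in\U$ such that Theorem \ref{thm:cyl} applies to both planes. There are no regular pairs in $\U\times O$, so alternative (b) holds for both. Approximate the common hyperplane by a rational hyperplane $H$ that contains $\xi$ and $\xi'$. If the approximation is close enough, then $O_H$ contains a plane through $\xi$ near $\Pi$ and a plane through $\xi'$ near $\Pi'$ to which (b) applies. Let $M$ be the hyperplane of $H$ given by Step 3. By Step 4,
\[
 \xi,\ \xi'\in M.
\]

Finally, $O_H$ contains a plane $\R v+\R w$ with $v\in W_1$. The subspace $W_1\cap H$ is rational and has codimension two in $H$. Perturb $v$ within it so that $\hull v=W_1\cap H$. Then perturb $w$ within $H$ so that it avoids all rational hyperplanes of $H$, and all subspaces $E+\R v$ with $E$ rational of codimension three in $H$. The resulting plane $\Pi_*$ is admissible in $H$.

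Every slice $S_t$ intersects both $x^-+W_1$ and $x^++W_1$. So (R) and Lemma \ref{lem:direction}(b) give $\ell(\Pi_*)=\R v$. By Step 3 we have $v\in M$, and since $M$ is rational,
\[
 W_1\cap H\subset M.
\]
But $\xi$ and $\xi'$ are independent modulo $W_1$, so together with $W_1\cap H$ they span $H$. This is impossible, because $M$ is a hyperplane of $H$.
\end{proof}

The statement for families, which is the form in which the problem is posed in \cite{DMN22}, now follows from Baire's theorem.

\begin{cor}\label{cor:families}
Let $N\ge4$.
\begin{itemize}
\item[(a)] For $F$ in a residual subset of $C^\infty(\T^N)$, the planes $\Pi$ with $(F,\Pi)\in\mathcal Z$ form an open and dense subset of $\Gr$.
\item[(b)] Let $P$ be a compact manifold. For a residual set of smooth families $(F_U,\Pi_U)_{U\in P}$, the parameters $U$ with $(F_U,\Pi_U)\in\mathcal Z$ form an open and dense subset of $P$.
\end{itemize}
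\end{cor}
\begin{proof}
Openness is clear in both cases. For (a), let $(O_i)$ be a countable base of $\Gr$. For each $i$, the functions $F$ for which $\{F\}\times O_i$ intersects $\mathcal Z$ form an open and dense set. For (b), let $(U_i)$ be dense in $P$. Any small change of $(F_{U_i},\Pi_{U_i})$ is realised by a small change of the family. So the condition $(F_{U_i},\Pi_{U_i})\in\mathcal Z$ is open and dense for each $i$. In both cases, intersect over $i$.
\end{proof}

\begin{bem}
\begin{itemize}
\item[(a)] The assumption $N\ge4$ gives $r\ge3$ in the proof of Theorem \ref{thm:cyl}, and it leaves room for the choices in Step 5 above. The case $N=3$ is covered by \cite{Zor84,Dyn93,Dyn99}.
\item[(b)] For $N=4$, the set of functions obtained in \cite{DN05} is open and dense, whereas the one in Corollary \ref{cor:families}(a) is only shown to be residual. Our argument is purely topological, and it says nothing about the measure of the complement of the zones.
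\end{itemize}
\end{bem}

The proof perturbs $F$ in two ways: by a function of one integer form, and to achieve (G). This suggests the following.

\begin{questions}
\begin{itemize}
\item[(a)] For $N>4$, does the set of functions whose stability zones are dense in $\Gr$ contain an open and dense set?
\item[(b)] Are the stability zones dense for the function $F(x)=\sum_{i=1}^N\cos2\pi x_i$, which describes a superposition of $N$ standing waves?
\end{itemize}
\end{questions}

\begin{thebibliography}{DMN22}

\bibitem[DMN22]{DMN22}
I.~A. Dynnikov, A.~Ya. Maltsev and S.~P. Novikov.
Geometry of quasiperiodic functions on the plane.
{\em Russian Mathematical Surveys}, 77(6):1061--1085, 2022. arXiv:2306.11257.

\bibitem[DN05]{DN05}
I.~A. Dynnikov and S.~P. Novikov.
Topology of quasi-periodic functions on the plane.
{\em Russian Mathematical Surveys}, 60(1):1--26, 2005. arXiv:math/0410464.

\bibitem[Dyn93]{Dyn93}
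I.~A. Dynnikov.
Proof of S.~P. Novikov's conjecture on the semiclassical motion of an electron.
{\em Mathematical Notes}, 53(5):495--501, 1993.

\bibitem[Dyn99]{Dyn99}
I.~A. Dynnikov.
The geometry of stability regions in Novikov's problem on the semiclassical motion of an electron.
{\em Russian Mathematical Surveys}, 54(1):21--59, 1999.

\bibitem[Fra89]{Fra89}
J.~Franks.
Realizing rotation vectors for torus homeomorphisms.
{\em Transactions of the American Mathematical Society}, 311:107--115, 1989.

\bibitem[GG73]{GG73}
M.~Golubitsky and V.~Guillemin.
{\em Stable Mappings and Their Singularities}.
Springer, 1973.

\bibitem[JS06]{JS06}
T.~H. J\"ager and J.~Stark.
Towards a classification for quasiperiodically forced circle homeomorphisms.
{\em Journal of the London Mathematical Society}, 73(3):727--744, 2006.

\bibitem[Mal24]{Mal24}
A.~Ya. Maltsev.
On the Novikov problem with a large number of quasiperiods and its generalizations.
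{\em Proceedings of the Steklov Institute of Mathematics}, 325, 2024. arXiv:2309.01475.

\bibitem[Nov82]{Nov82}
S.~P. Novikov.
The Hamiltonian formalism and a many-valued analogue of Morse theory.
{\em Russian Mathematical Surveys}, 37(5):1--56, 1982.

\bibitem[Nov99]{Nov99}
S.~P. Novikov.
Levels of quasiperiodic functions on a plane, and Hamiltonian systems.
{\em Russian Mathematical Surveys}, 54(5), 1999. arXiv:math-ph/9909032.

\bibitem[Zor84]{Zor84}
A.~V. Zorich.
A problem of Novikov on the semiclassical motion of an electron in a uniform almost rational magnetic field.
{\em Russian Mathematical Surveys}, 39(5):287--288, 1984.

\end{thebibliography}

\end{document}
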